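\documentclass{article}
\usepackage{amssymb,amsmath,amsthm,fullpage}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{conjecture*}{Conjecture}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\deff}{def}
\DeclareMathOperator{\Sec}{Sec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\NXt}{N_{X/\PP^N}(-1)}

\begin{document}
\title{Entry loci and the optimal range of the duality defect conjecture in even dimension}
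\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The duality defect conjecture predicts that a smooth nonlinear $n$-fold in $\PP^N$ has a dual hypersurface when $N<3n/2$. For even $n$ we prove this for all $N\le 2n-4$, with the spinor tenfold as the only exception. Projected Grassmannians of lines show that the bound is optimal. We also classify the dual defective manifolds with $N\le 2n-2$ in every even dimension not divisible by $8$. Both results come from a proof of the conjecture of Ionescu and Russo on quadratic entry loci for secant defective manifolds of duality defect at least two.
\end{abstract}

\section{Introduction}

Let $X\subset\PP^N$ be a smooth complex projective variety of dimension $n$, let $X^\vee$ be its dual variety, and let $\deff(X)=N-1-\dim X^\vee$ be its \emph{duality defect}. Our subject is the following \emph{duality defect conjecture}, attributed to Landman.

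\begin{conjecture*}
If $X$ is not linear and $n>2N/3$, then $\deff(X)=0$.
\end{conjecture*}

Jorgenson \cite[Theorem 5.1]{Jo} proved it in codimension $3$ when $n$ is even. We keep the parity assumption, allow any codimension, and find the range in which the conclusion holds. Write $S_{10}\subset\PP^{15}$ for the spinor tenfold.

\begin{theorem}\label{range}
Let $X\subset\PP^N$ be smooth and nonlinear of even dimension $n$.
\begin{enumerate}
\item If $N\le 2n-4$, then $\deff(X)=0$, unless $X$ is $S_{10}$ in its linear span.
\item If $N\le 2n-2$ and $n\equiv4\pmod 8$, then $\deff(X)=0$.
\end{enumerate}
\end{theorem}

The first bound is optimal for every $n=4s-2\ge6$, since $\Gr(2,2s+1)$ has defect $2$ and projects isomorphically to $\PP^{2n-3}$. The second is optimal because of $\PP^1\times\PP^{n-1}\subset\PP^{2n-1}$. The theorem contains the conjecture for all even $n$.

It follows from a structure theorem. The \emph{secant defect} of $X$ is $\delta=2n+1-\dim\Sec X$. One calls $X$ an \emph{LQEL manifold} if two general points lie on a $\delta$-dimensional quadric contained in $X$.

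\begin{theorem}\label{main}
Let $X\subset\PP^N$ be smooth and nonlinear with $\Pic X=\ZZ\,\OO_X(1)$ and $\delta>0$; both conditions hold if $N\le2n-2$. Suppose $k=\deff(X)\ge2$. Then $\delta=k+2\le 6$ and $X$ is an LQEL manifold. If $n$ is even, one of the following holds:
\begin{enumerate}
\item[(a)] $k=4$ and $X=S_{10}$;
\item[(b)] $k=2$ and $X$ is $\Gr(2,2s+1)$ in its Pl\"ucker embedding or an isomorphic projection of it;
\item[(c)] $k=2$, $b_4(X)=1$, and $8$ divides $n$.
\end{enumerate}
\end{theorem}

Case (c) occurs for general codimension $2$ linear sections of $S_{10}$.

The duality defect conjecture is a consequence of Hartshorne's conjecture on complete intersections \cite{Ha}. The codimension $2$ case is due to Ein \cite{Ein} and to Holme and Schneider. Oaland and Jorgenson checked finitely many further cases by computer; see \cite{Jo}. Fedorov \cite{Fe} proved it in codimension at most $5$ and for $n\ge3(N-n)-2$. Ionescu and Russo \cite[Section 4]{IR} conjecture that every dual defective manifold with cyclic Picard group is LQEL, and they single out the inequality $k\ge 2n-N-1$ as one half of that problem. Theorem \ref{main} proves this inequality whenever $k\ge2$.

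The proof has two parts. On the dual side, an identity in $H^6$ of the conormal variety shows that $c_3(\NXt)$ is not an integer multiple of the cube of the hyperplane class. This gives $\delta\le6$. The idea of combining such an identity with Hwang's nondegeneracy theorem is Fedorov's, who used it for smooth $X^\vee$. Another version of \cite{Fe} also studies the secant defect, and we make no claim of novelty for the inequality $\delta\le6$.

The main work is to close the gap between $k+2$ and $6$. The entry loci of $X$ are Fano manifolds. We show that when they are not quadrics they extend, inside $X$, to larger intersections of quadrics. For $\delta=6$ the Lefschetz theorem then gives a contradiction. For $\delta=5$ a nontrivial class in $H^6(X)$ forces the discriminant curve of a family of pencils of quadrics to be disconnected or to have a trivial double cover. A degree count excludes both.

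Section 2 collects the results we quote. Section 3 treats the conormal variety and Section 4 the entry loci. Section 5 excludes $\delta=5$ for $k=2$, and Section 6 finishes the proofs.

\section{Preliminaries}

We work over $\CC$. Cohomology has rational coefficients unless stated otherwise, $P(\cdot)$ is the bundle of lines, $\PP^N=P(V)$, and $h$ is the hyperplane class of $X$. We use the same letter for a linear space and the underlying vector space. The numbers $\deff(X)$ and $\delta$ do not change under isomorphic projection, and $X$ projects isomorphically to $\PP^{2n+1-\delta}$.

\begin{theorem}[\cite{La}, \cite{GM}]\label{lef}
The restriction $H^j(\PP^N,\ZZ)\to H^j(X,\ZZ)$ is an isomorphism for $j<\delta$. If $T\subset\PP^r$ is a complete intersection, possibly singular, then the pair $(\PP^r,T)$ is $(\dim T)$-connected.
\end{theorem}

\begin{theorem}[\cite{Ein}, \cite{Zak}]\label{ein}
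Let $X$ be smooth and nonlinear with $k=\deff(X)>0$. Then $k\le N-n-1$, and $n=2m+k$ for an integer $m\ge1$. A general tangent hyperplane is tangent along a linear $\PP^k$, whose lines have anticanonical degree $m+k+1$.
\end{theorem}

For a general point $x\in X$, let $Y\subset P(T_xX)$ be the variety of lines in $X$ through $x$, and let $\eta$ be its hyperplane class.

\begin{theorem}[{\cite{Hw}, \cite{AC}}]\label{hwang}
Suppose $\Pic X=\ZZ h$ and $-K_X=ih$ with $i\ge(n+3)/2$. Then $Y$ is smooth, irreducible and nondegenerate of dimension $i-2$. If $\ch_2(T_X)=\kappa h^2$, then $-K_Y\equiv(\kappa+\frac12\dim Y)\eta$.
\end{theorem}

\begin{theorem}[{\cite[Sections 1 and 2]{Ru}, \cite[Theorem 2.2]{IRcc}}]\label{lqel}
Let $X$ be an LQEL manifold. The components of its general entry locus are smooth quadrics. If $\delta\ge3$, then $X$ is Fano with $\Pic X=\ZZ h$, and $Y$ is a linearly normal LQEL manifold of secant defect $\delta-2$ with $\Sec Y=P(T_xX)$. If $\delta=2$ and $X$ is linearly normal with $b_2(X)\ge2$, then $X$ is a Segre product of two projective spaces.
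\end{theorem}

\begin{theorem}[\cite{Mok}]\label{mok}
Let $X$ be Fano with $\Pic X=\ZZ h$. If $Y$ is the Segre variety $\PP^1\times\PP^e$ spanning $P(T_xX)$, then $X\cong\Gr(2,e+3)$. If $Y=\Gr(2,5)\subset\PP^9=P(T_xX)$, then $X\cong S_{10}$.
\end{theorem}

Until the end of Section 5, $X$ satisfies the hypotheses of Theorem \ref{main}. After projecting we assume $\Sec X=\PP^N$. Thus
\[
n=2m+k,\qquad -K_X=(m+k+1)h,\qquad c:=N-n=n+1-\delta\ge k+1 .
\]
In particular $m\ge3$ if $k=2$ and $\delta\ge5$. We have $c_1(\NXt)=mh$. Whenever $\ch_j(\NXt)$ is a multiple of $h^j$, we write it as $p_jh^j/j!$. If $b_4(X)=1$, then $\ch_2(T_X)=\frac12(k+1-p_2)h^2$, and we put
\[
g=\tfrac12(m+p_2).
\]

\section{Dual varieties and the third Chern class}

Let $Z=P(\NXt^\vee)$ be the conormal variety, and let $\pi:Z\to X^*$ be the Stein factorization of $Z\to X^\vee$. Let $\xi$ be the hyperplane class of the dual space, so that $\Pic Z=\ZZ h\oplus\ZZ\xi$. The Hessian of the tangent hyperplane section is a quadratic form on the pullback of $T_X$ to $Z$, with values in $\OO(h+\xi)$. Its kernel is identified with $\ker d(Z\to\PP^{N\vee})$.

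\begin{lemma}\label{bundle}
There is a smooth open set $U\subset X^*$ such that $X^*\setminus U$ has codimension at least $3$, $Z\setminus\pi^{-1}U$ has codimension at least $2$, and $\pi^{-1}U=P(W)$ for a subbundle $W\subset V\otimes\OO_U$ of rank $k+1$. The Hessian has constant rank $2m$ on $\pi^{-1}U$.
\end{lemma}
\begin{proof}
A prime divisor of $Z$ that does not dominate $X^*$ has class a positive multiple of $\xi$, so its image is a divisor. Hence the set $U$ over which the fibres have dimension $k$ satisfies both codimension bounds. As $U$ is normal, the fibres form a family of cycles of degree one, and so define a map to the Grassmannian. This gives $W$, and $U$ is smooth because $P(W)\subset Z$ is.

Let $L$ be the fibre over a point where the differential of $U\to\PP^{N\vee}$ has kernel of dimension $e$. The kernel of the Hessian on $N_{L/X}$ is $\OO_L^e$. The quotient has rank $2m-e$ and a nondegenerate form with values in $\OO_L(1)$, so it has degree $m-e/2$. Since $\deg N_{L/X}=m$, we get $e=0$.
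\end{proof}

\begin{lemma}\label{g}
If $b_4(X)=1$, then $g>0$. If also $k=2$, then $g$ is an even integer.
\end{lemma}
\begin{proof}
By Theorem \ref{hwang}, $-K_Y\equiv(\dim Y+1-g)\eta$, so a curve section of $Y$ has canonical degree $(g-2)\deg Y$. Since $Y$ is nondegenerate of codimension $m\ge1$, we have $\deg Y\ge2$ and therefore $g>0$.

Let $k=2$ and let $L=\PP^2$ be a general contact locus. The bundle $N_{L/X}(-2)$ has a nondegenerate symmetric form with values in $K_L$. Serre duality gives $h^0=h^2$ and a symplectic form on $H^1$, so its Euler characteristic is even. As $c_1(N_{L/X})=m$ and $\ch_2(N_{L/X})=-p_2/2$, Riemann--Roch gives $\chi(N_{L/X}(-2))=-g$.
\end{proof}

\begin{theorem}\label{key}
If $\delta\ge5$, then $c_3(\NXt)\notin\ZZ h^3$ in $H^6(X,\QQ)$.
\end{theorem}
\begin{proof}
Suppose otherwise. Using Theorem \ref{lef} for $j=2$, write $c_j(\NXt)=c_jh^j$ with $c_j\in\ZZ$ for $j=2,3$. Then
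\[
u:=\tfrac16(2p_3+3p_2+m)=\tfrac16m(m+1)(2m+1)-(m+1)c_2+c_3
\]
is an integer. Let $\widehat T\subset V\otimes\OO_X$ be the bundle of affine tangent spaces. By Lemma \ref{bundle}, the bundle $\widehat T/W$ on $P(W)$ has a nondegenerate form with values in $\OO(\xi-h)$. So the odd components of $\ch(\widehat T/W)\,e^{(h-\xi)/2}$ vanish. In degree one this says $c_1(W^\vee)=m\xi$. In degree three it gives
\begin{equation}\label{id}
u\,h^3-g\,\xi h^2+\Bigl(\tbinom{m+1}{2}\xi^2-c_2(W)\Bigr)h\ \in\ \pi^*H^6(U).
\end{equation}
If $k\ge3$, then $1,h,h^2,h^3$ are independent over $H^*(U)$. So $g=0$, contradicting Lemma \ref{g}.

Let $k=2$. Substituting $h^3=m\xi h^2-c_2(W)h-c_3(W)$ in \eqref{id} gives
\[
g=um,\qquad (u+1)\,c_2(W)=\tbinom{m+1}{2}\xi^2 .
\]
Hence $u\ge1$, and $c_2(W)=b\,\xi^2$ with $b\le m(m+1)/4$.

We bound $b$ from below. Note that $\Pic U=\ZZ\xi$. The bundle $W^\vee$ has no rank one subsheaf of positive degree, because $H^0(Z,\OO(h-j\xi))=0$ for $j>0$. It is globally generated, and it has no nonzero map to $\OO_U$. Indeed, such a map would give a point common to all contact loci, and $X$ would be a cone. So either $W^\vee$ is slope semistable, or its Harder--Narasimhan factors have ranks $2$ and $1$ and first Chern classes $(m-j)\xi$ and $j\xi$, with $1\le j<m/3$.

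Restrict to a general complete intersection surface of high degree in $X^*$. It lies in $U$, and we apply Flenner's restriction theorem and Bogomolov's inequality \cite[Theorems 7.1.1 and 3.4.1]{HL}. In the unstable case $m\ge4$ and
\[
b\ge\tfrac14(m-j)^2+j(m-j)\ge\tfrac14(m-1)(m+3)>\tfrac14m(m+1),
\]
which is impossible. In the semistable case $b\ge m^2/3$. As $m\ge3$, this forces $m=3$ and $u=1$. Then $g=3$ is odd, contradicting Lemma \ref{g}.
\end{proof}

\begin{corollary}\label{six}
We have $\delta\le6$. If $\delta\ge5$ and $X$ contains a variety $T$ of dimension at least $6$ that is a complete intersection in its span, then $H^6(X)\ne\QQ h^3$.
\end{corollary}
\begin{proof}
The first claim follows from Theorems \ref{lef} and \ref{key}. For the second, $H_6(T,\ZZ)$ contains a class of degree one by Theorem \ref{lef}. So an integral class in $\QQ h^3$ lies in $\ZZ h^3$.
\end{proof}

\section{Entry loci}

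Blow up the diagonal of $X\times X$, with exceptional divisor $E$. The secant lines form a subbundle $\LL\subset V\otimes\OO$ of rank $2$ with $c_1(\LL)=E-h_1-h_2$, where subscripts denote pullback from the two factors. Let $\zeta$ be the pullback of the hyperplane class under $P(\LL)\to\PP^N$. For a linear space $\Lambda$ disjoint from $X$, let $D_\Lambda\subset P(\LL)$ be its preimage. It is smooth if $\Lambda$ is general. Exchanging the factors defines an involution $\tau$ of $D_\Lambda$.

The next lemma is a variant of Hartshorne's proof of Barth's theorem \cite{Ha}. It holds for any smooth projective $X$.

\begin{lemma}\label{compare}
Suppose projection from $\Lambda$ maps $X$ to $\PP^{2n-2j}$. If $\gamma\in H^{2j}(X)$ and $\gamma_1=\gamma_2$ in $H^{2j}(D_\Lambda)$, then $\gamma\in\QQ h^j$.
\end{lemma}
\begin{proof}
On $D_\Lambda$ we have $h_1=h_2$, so we may assume $\gamma h^{n-j}=0$. The diagonal of $\PP^{2n-2j}$ pulls back to the class $\sum_ih_1^ih_2^{2n-2j-i}$ on $X\times X$. This class is represented by a cycle supported on the diagonal of $X$ and the image of $D_\Lambda$. Hence, for every $\beta\in H^{2j}(X)$,
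\[
0=\int_{X\times X}(\gamma_1-\gamma_2)\,\beta_1\sum_ih_1^ih_2^{2n-2j-i}=\deg(X)\int_X\gamma\beta h^{n-2j}.
\]
By hard Lefschetz, $\gamma=0$.
\end{proof}

\begin{lemma}\label{chern}
Let $\Lambda$ be a general point or line, and put $H=h_1$ on $D_\Lambda$. Then $h_2=H$ and $E=H-\zeta$. If $\Lambda$ is a point, then $-K_{D_\Lambda}=(k+2)H$. If $k=2$ and $b_4(X)=1$, then
\begin{equation}\label{ch2}
\ch_2(T_{D_\Lambda})=(2-p_2)H^2-(m+1)H\zeta .
\end{equation}
\end{lemma}
\begin{proof}
Since $\Lambda\cap X=\emptyset$, both $\OO(-h_1)$ and $\OO(-h_2)$ map isomorphically to $\LL/\OO(-\zeta)$. This gives the first two equalities, and shows that the relative tangent bundle of $P(\LL)$ restricts to $\OO(-E)$. The tangent sequence of a blow-up now gives
\[
\ch(T_{D_\Lambda})=\ch(T_X)_1+\ch(T_X)_2-(1-e^{-E})\bigl(\ch(T_X)_1-e^{E}\bigr)+e^{-E}-(N-\dim\Lambda)e^{\zeta}.
\]
For a point, the degree one part is $(2(m+k+1)-n)H$. For $k=2$, since $\zeta^2=0$, the degree two part is $(3-p_2)H^2-(m+3)HE+(m+2)E^2$.
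\end{proof}

Fix a general $v\in\PP^N$ and a component $D$ of $D_v$. It has dimension $\delta$. The first projection $D\to X$ is finite, so $H$ is ample. The fixed locus $R=D\cap E$ of $\tau$ is a smooth member of $|H|$. Hence $\tau$ preserves $D$, and $\rho:D\to\bar D=D/\tau$ is a double cover of smooth varieties. It is given by
\[
t^2=q,\qquad t\in H^0(D,\OO(1)),\quad q\in H^0(\bar D,\OO(2)),
\]
where $\{q=0\}$ is smooth. Projection from $v$ induces a finite map $\varphi:\bar D\to P(V/v)$, which is birational onto its image by the trisecant lemma. We have $-K_{\bar D}=(k+3)H$. The Kobayashi--Ochiai theorem \cite{KO} gives $\delta\ge k+2$, and gives $\bar D=\PP^\delta$ if equality holds. In that case $D$ maps onto a quadric. Together with Corollary \ref{six}, this proves:

\begin{lemma}\label{cases}
Either $\delta=k+2\le6$ and $X$ is an LQEL manifold, or $(k,\delta)$ is $(3,6)$, $(2,6)$ or $(2,5)$.
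\end{lemma}

\begin{proposition}\label{leaf}
In the last three cases put $r=\delta-k-2$. Then $D$ embeds in $X$ as a complete intersection of $r+1$ quadrics in a linear space $\Pi\ni v$. There is a complete intersection $D^+\subset X$ of $r+1$ quadrics in a linear space $\Pi^+\supset\Pi$, of dimension $\delta+r$, such that $D=D^+\cap\Pi$ transversally. The normal bundle $N_{D/D^+}$ is the image of $H^0(N_{D/X}(-1))\otimes\OO_D(1)$.
\end{proposition}
\begin{proof}
\emph{Step 1: the possibilities for $\bar D$.} If $r=1$, then $\bar D$ is a quadric \cite{KO}, and $\varphi$ is an embedding because it is birational onto its image.

If $r=2$, then $\bar D$ is a del Pezzo sixfold. As $|H|$ is birational, $\bar D$ is a cubic, an intersection of two quadrics, or $\Gr(2,5)$ \cite{Fu}. By \eqref{ch2} and the equality $\ch(\rho^*T_{\bar D})=\ch(T_D)+e^{2H}-e^H$, the class $\ch_2(T_{\bar D})$ is a multiple of $H^2$. This excludes $\Gr(2,5)$, where it is $\frac32\sigma_2+\frac12\sigma_{11}$. So $\varphi$ is an embedding, or else the projection of an intersection of two quadrics $Q_1,Q_2$ from a point $o$. In the latter case $o$ is not the vertex of a quadric of the pencil, as $\varphi$ is birational. So the locus $Q_1(o,\cdot)=Q_2(o,\cdot)=0$, where $\varphi$ is not an immersion, has codimension $2$. We remove this locus until that case is excluded.

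\emph{Step 2: normal bundles.} Let $\NN$ and $\bar\NN$ be the normal bundles of the immersions $D\to X$ and $\varphi$, and put $M=\bar\NN(-1)$. Projection from $v$ gives a map $\NN\to\rho^*\bar\NN$. Since $\rho_*\OO_D=\OO\oplus t\,\OO(-1)$, it has the form
\begin{equation}\label{df}
e\longmapsto\psi(te)+t\,\psi(e)
\end{equation}
for a unique $\psi:\rho_*\NN\to M$. Both of these bundles have rank $2c-2$. Both have determinant $\OO(2m-c-1)$, because $\det\NN=\OO(m-1)$ and $\det\bar\NN=\OO(N-k-3)$. By Terracini's lemma two general tangent spaces of $X$ span $\PP^N$, so $\psi$ is generically surjective. Hence $\psi$ is an isomorphism, and multiplication by $t$ defines $\theta:M\to M(1)$ with $\theta^2=q$.

Let $\Pi$ be the span of $v$ and the image of $D$. We have
\[
0\to M_0\to M\to(V/\Pi)\otimes\OO\to0,
\]
where $M_0(1)$ is the normal bundle of $\bar D$ in $P(\Pi/v)$. In the cubic case and the projected case, $M_0=\OO(2)$. Then $\theta$ preserves $M_0$, so $q$ is a square, which is false. Hence $\bar D$ is embedded as an intersection of $r$ quadrics, $M_0=\OO(1)^r$, and $D\subset\Pi$ is as claimed. Also $H^0(\NN(-1))=H^0(M_0(-1))$.

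The composite $M_0\xrightarrow{\theta}M(1)\to(V/\Pi)\otimes\OO(1)$ is a constant linear map $\theta_0:\CC^r\to V/\Pi$. Since $\theta^2=q$, its kernel is $\theta$-stable. A nonzero kernel would give a matrix of linear forms, of size $1$ or $2$, with square $q$. Then $q=l_1^2+l_2l_3$ for linear forms $l_i$, and $\{q=0\}$ would be singular. So $\theta_0$ is injective. Let $\Pi^+/\Pi$ be its image.

By adjunction $M_0\subset\rho_*\NN$ gives a map $\OO_D(1)^r\to\NN$, whose direct image is the subbundle $M_0\oplus\theta M_0(-1)$ of $M$. So $\OO_D(1)^r$ is a subbundle, and the quotient $\NN'$ satisfies $\rho_*\NN'=(V/\Pi^+)\otimes\OO$. By \eqref{df}, the natural map $\NN\to(V/\Pi)\otimes\OO(1)$ restricts to $\theta_0$ on $\OO_D(1)^r$. On the quotients it induces the standard exact sequence
\begin{equation}\label{mf}
0\to\NN'\to\rho^*\rho_*\NN'(1)=(V/\Pi^+)\otimes\OO_D(1)\to\tau^*\NN'(1)\to0 .
\end{equation}
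In particular $\NN\to(V/\Pi)\otimes\OO(1)$ is injective on fibres, so $X\cap\Pi=D$ as schemes near $D$.

\emph{Step 3: the extension.} The scheme $X\cap\Pi^+$ is the zero locus of a section of $(V/\Pi^+)\otimes\OO_X(1)$. By \eqref{mf}, the normal derivative of this section along $D$ has constant rank, with kernel $\OO(1)^r$ and cokernel $\tau^*\NN'(1)$. Locally, the equations with independent derivatives cut out a smooth germ of dimension $\delta+r$ containing $D$. Suppose the remaining equations do not vanish on this germ. Their lowest order term along $D$, of some order $j\ge2$, does not depend on the choices. It is a nonzero section of $\Sym^j(\OO(-1)^r)\otimes\tau^*\NN'(1)$. There is no such section, since $\rho_*\NN'$ is trivial.

So $X\cap\Pi^+$ is smooth of dimension $\delta+r$ along $D$. Let $D^+$ be its component containing $D$. Every component of $D^+\cap\Pi$ has dimension at least $\delta$, so it meets $D$ in $\Pi=\PP^{\delta+r+1}$. Hence $D^+\cap\Pi=D$, transversally.

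Finally choose a general flag from $\Pi$ to $\Pi^+$. The corresponding sections $D=D_0\subset\dots\subset D_r=D^+$ are reduced and connected. If $D_{i-1}$ is a complete intersection, the restriction sequence and $H^1(\mathcal I_{D_i})=0$ give $H^1(\mathcal I_{D_i}(1))=0$. So the quadrics defining $D_{i-1}$ lift to $D_i$, and they cut out $D_i$ by degree. By induction $D^+$ is a complete intersection.
\end{proof}

\begin{corollary}\label{notsix}
The cases $(k,\delta)=(3,6)$ and $(2,6)$ do not occur.
\end{corollary}
\begin{proof}
Here $\dim D^+\ge7$, so $H^6(D^+)=\QQ h^3$ by Theorem \ref{lef}. Thus for $\gamma\in H^6(X)$ the class $\gamma_1$ is a multiple of $H^3$ on each component of $D_v$, and $\gamma_2=\tau^*\gamma_1=\gamma_1$. Lemma \ref{compare} gives $H^6(X)=\QQ h^3$, contradicting Corollary \ref{six}.
\end{proof}

\section{Duality defect two and secant defect five}

\begin{theorem}\label{notfive}
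The case $(k,\delta)=(2,5)$ does not occur.
\end{theorem}

Suppose it does. Then $N=2n-4$, and each $D$ is a hyperplane section of an intersection $D^+$ of two quadrics in $\Pi^+=\PP^8$. We call $\Pi^+$ with its pencil of quadrics a \emph{leaf}. As $\ch_2(T_D)=0$, formula \eqref{ch2} gives $p_2=2$. Then $m\equiv2\pmod4$ by Lemma \ref{g}, so
\begin{equation}\label{msix}
m\ge6 .
\end{equation}

For $w\in\Pi^+$ outside the base locus, let $q_w$ be the member of the pencil through $w$, and let $\Pi_w=\{q_w(w,\cdot)=0\}$. Every point of $D^+\cap\Pi_w$ lies on a secant or tangent line of $D^+$ through $w$. Since $\dim D_v=5$, the quadric $q_v$ is smooth at $v$, and $\Pi_v=\Pi$. For general $w\in\Pi^+$, the section $D^+\cap\Pi_w$ is therefore a component of the entry locus of $w$. By the last assertion of Proposition \ref{leaf}, its leaf is again $\Pi^+$.

Choose a smooth projective model $\mathcal B$ of the irreducible family of leaves, carrying subbundles $\Pi^+\subset V\otimes\OO$ of rank $9$ and $\mathcal P\subset\Sym^2\Pi^{+\vee}$ of rank $2$. We have just seen that $P(\Pi^+)\to\PP^N$ is generically finite, and that the points over a general $v$ correspond to the components of $D_v$.

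Let $\ell\subset\PP^N$ be a general line and $B\subset P(\Pi^+)$ its preimage. This is a smooth irreducible curve, of some degree $\nu$ over $\ell$. We pull $\Pi^+$ and $\mathcal P$ back to $B$, and write $v$ for the tautological point of $\Pi^+$.

\begin{lemma}\label{family}
At every point of $B$, the point $v$ is outside the base locus, and $q_v$ has rank at least $3$ and is smooth at $v$. The base loci form a flat family $\DD^+\subset X\times B$, and their sections by the hyperplanes $\Pi_v$ form a family isomorphic to $D_\ell$.
\end{lemma}
\begin{proof}
Consider the points $w$ of $P(\Pi^+)\to\mathcal B$ at which one of the following holds: $w$ is a base point; $q_w$ is singular at $w$; or $q_w$ has rank at most $2$ while the general member of the pencil has larger rank. These points are not dense in any fibre. In a general fibre they have codimension at least $2$, since there all members have rank at least $7$. So $B$ avoids them.

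The $\Pi_v$ thus form a subbundle $\Pi\subset\Pi^+$ on $B$. Locally on $B$, a member of the pencil not vanishing at $v$ restricts on $\Pi$ to $t^2-q$, with $q$ a form on $\Pi/v$. The restriction of $q_v$ is also a form on $\Pi/v$. Divide it by a power of a local parameter to obtain a form $q'$ that is nonzero on each fibre. Then $\DD=\{q'=t^2-q=0\}$ is flat over $B$, so it lies in $X\times B$. Sending a point $p$ to the length two subscheme on the line $\langle p,v\rangle$ defines a finite birational map $\DD\to D_\ell$. It is an isomorphism because $D_\ell$ is smooth.

Hence the fixed locus $\{t=q=q'=0\}$ of $\tau$ is smooth. Its generic fibre is cut out by two quadrics in $\PP^6$, so it has a section over $B$ by the Tsen--Lang theorem. A section meets every fibre at a smooth point, so $q$ has rank at least $2$ on every fibre. Every pencil over $B$ therefore has a member of rank at least $3$. By the first paragraph, $q_v$ has rank at least $3$ as well. So $q_v|_\Pi$ is nowhere zero, and no pencil has a fixed component. The assertions follow.
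\end{proof}

Let $S=P(\mathcal P)\to B$ be the ruled surface of quadrics. Let $F$ be the class of a fibre and $L=\OO_S(1)$. Let $\sigma\subset S$ be the section given by $q_v$, and put
\[
a=L\cdot\sigma,\qquad d=\deg\Pi^{+\vee}\ge0 .
\]
Evaluation at $v$ shows that $\mathcal P$ is an extension of a line bundle of degree $2\nu$ by one of degree $-a$. So $L^2=a-2\nu$. The form $q_v(v,\cdot)$ gives $\deg(\Pi^+/\Pi)=a+\nu$.

By Lemma \ref{family}, $D_\ell$ is the zero locus of a section of $\mathcal P^\vee(2H)$ on $P(\Pi)$. Hence
\[
\ch_2(T_{D_\ell})=(\deg\Pi-2a+4\nu)\,HF .
\]
Comparing with \eqref{ch2} gives $\deg\Pi^\vee=(m+5)\nu-2a$, and so
\begin{equation}\label{degree}
d=(m+4)\nu-3a .
\end{equation}

Let $C\subset S$ be the scheme of singular quadrics. A quadric of corank one in $\PP^8$ has two rulings, and these define an \'etale double cover of the corank one locus.

\begin{lemma}\label{component}
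There is a connected component of $C$ on which every quadric has corank one and the double cover of rulings is trivial.
\end{lemma}
\begin{proof}
By Corollary \ref{six} there is a class $\gamma\in H^6(X)\setminus\QQ h^3$. Let $f:\mathcal Q\to S$ be the universal quadric. It is the blow-up of the smooth variety $P(\Pi^+)$ over $B$ along $\DD^+$, and the exceptional divisor is a $\PP^1$-bundle over $\DD^+$. Restricting to this divisor and integrating along its fibres gives a surjection $H^8(\mathcal Q)\to H^6(\DD^+)$, by the exact sequence of the blow-up square. Let $\tilde\gamma$ be a preimage of $\gamma|_{\DD^+}$.

A quadric in $\PP^8$ of corank $e$ has the rational cohomology of $\PP^7$, except for one further class in degree $7+e$ when $e$ is odd. So $R^jf_*\QQ$ is zero or generated by a power of $h$ for $j\le7$. The sheaf $\mathcal R=R^8f_*\QQ/\QQ h^4$ has nonzero stalks exactly on the corank one locus. There it is the rank one local system of the double cover.

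Suppose $\tilde\gamma$ gives the zero section of $\mathcal R$. By the Leray spectral sequence, $\tilde\gamma$ is then restricted from $P(\Pi^+)\times_BS$. So $\gamma|_{\DD^+}$ is a combination of $H^3$ and $H^2F$. Then $\gamma_1$ is $\tau$-invariant on $D_\ell\subset\DD^+$, contradicting Lemma \ref{compare}.

So the section is nonzero. Its support is closed in $S$, and it is open in the corank one locus, which is open in $C$. Any connected component of the support is as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{notfive}]
Let $C_1$ be the component given by Lemma \ref{component}. On $C_1$ the cokernel $K$ of $\Pi^+\otimes L^{-1}\to\Pi^{+\vee}$ is a line bundle, and $\Pi^+/K^{-1}$ carries a nondegenerate form of rank $8$ with values in $L$. Its discriminant trivializes the square of $\det\Pi^+\otimes K\otimes L^{-4}$, and the associated double cover is the cover of rulings. Hence
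\begin{equation}\label{K}
K\cong(L^4\otimes\det\Pi^{+\vee})|_{C_1}.
\end{equation}

\emph{Case 1: $C=S$.} By \eqref{K} the vertices of the quadrics in a general leaf trace out a curve. By Bertini's theorem this curve lies in the base locus $D^+$, which is singular along it. It meets the smooth hyperplane section $D$, a contradiction.

In the other cases $C$ is a curve of class $9L+2dF$. It does not contain $\sigma$, since $q_v$ is a general member of a general pencil.

\emph{Case 2: $C$ is a connected curve.} Then $C=C_1$, and the direct image of $K$ on $B$ is $\Pi^{+\vee}$. By \eqref{K} we have
\[
0\to L^{-5}\otimes\det\Pi^+\to L^4\otimes\det\Pi^{+\vee}\to K\to0 .
\]
Pushing forward gives a surjection $\Pi^{+\vee}\to\Sym^3\mathcal P\otimes\det\mathcal P\otimes\det\Pi^+$. As $\Pi^{+\vee}$ is globally generated, the slope $\frac52(2\nu-a)-d$ of this quotient is nonnegative. By \eqref{degree} this means $a\ge2(m-1)\nu$. But $d\ge0$ gives $3a\le(m+4)\nu$. So $m\le2$, contradicting \eqref{msix}.

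\emph{Case 3: $C$ is a disjoint union of curves $C_1$ and $C_2$.} Then $C$ contains no fibre. Put $\alpha_i=C_i\cdot F$, so that $\alpha_i\ge1$ and $\alpha_1+\alpha_2=9$. The generalized eigenspaces of the pencil give an orthogonal decomposition $\Pi^+=\Pi_1\oplus\Pi_2$ in which $\Pi_i$ has discriminant $C_i$. Thus $C_i\equiv\alpha_iL+2d_iF$, with $d_i=\deg\Pi_i^\vee\ge0$ and $d_1+d_2=d$. The equation $C_1\cdot C_2=0$ reads
\begin{equation}\label{disjoint}
2\alpha_1d_2+2\alpha_2d_1=\alpha_1\alpha_2(2\nu-a).
\end{equation}
It implies $2d\le8(2\nu-a)$. By \eqref{degree} and \eqref{msix},
\[
a\le(4-m)\nu\le-2\nu .
\]
On the other hand $C_i\cdot\sigma=\alpha_ia+2d_i\ge0$, and \eqref{disjoint} can be rewritten as
\[
\alpha_1(C_2\cdot\sigma)+\alpha_2(C_1\cdot\sigma)=\alpha_1\alpha_2(a+2\nu).
\]
Hence $a=-2\nu$ and $C\cdot\sigma=0$. But then $C\cdot\sigma=9a+2d=(2m+2)\nu>0$, a contradiction.
\end{proof}

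\section{The classification}

\begin{lemma}\label{descend}
Let $X$ be any LQEL manifold with $\delta=2j\ge4$ and $b_{2j}(X)\ge2$. Then $b_{2j-2}(Y)\ge2$. If $j=2$, then $X$ is isomorphic to a Grassmannian of lines.
\end{lemma}
\begin{proof}
Project so that $\Sec X=\PP^N$, and take $\gamma\in H^{2j}(X)\setminus\QQ h^j$. By Lemma \ref{compare}, $\gamma$ is not a multiple of $h^j$ on some quadric in the entry locus of a general point. So it takes different values on the two rulings of this quadric. Thus two nonhomologous $\PP^j$'s pass through a general point of $X$. They are the cones over two nonhomologous $\PP^{j-1}$'s in $Y$, which gives $b_{2j-2}(Y)\ge2$.

If $j=2$, Theorem \ref{lqel} shows that $Y$ is a Segre product whose secant variety fills its span. So $Y=\PP^1\times\PP^e$, and Theorem \ref{mok} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If $N\le2n-2$, then $\delta\ge3$, and $\Pic X=\ZZ h$ by Theorem \ref{lef}. By Lemma \ref{cases}, Corollary \ref{notsix} and Theorem \ref{notfive}, $X$ is LQEL with $\delta=k+2\le6$. Now let $n$ be even, so that $k$ is $2$ or $4$.

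Let $k=4$. Then $X$ contains a six-dimensional quadric, so $b_6(X)\ge2$ by Corollary \ref{six}. Applying Lemma \ref{descend} to $X$ and then to $Y$ shows that $Y$ is a Grassmannian of lines. It is linearly normal and its secant variety fills $P(T_xX)$, so it is $\Gr(2,4)$ or $\Gr(2,5)$. The first gives $n=6$ and $c=1$, contradicting $c\ge k+1$. The second gives $X\cong S_{10}$ by Theorem \ref{mok}. As $\Sec S_{10}=\PP^{15}$, there are no nontrivial isomorphic projections. This is (a).

Let $k=2$. If $b_4(X)\ge2$, then $X\cong\Gr(2,e)$ by Lemma \ref{descend}. For even $e$ the dual variety is the Pfaffian hypersurface, so $e$ is odd. This is (b). If $b_4(X)=1$, then $\ch_2(T_D)=H^2$ for the quadric fourfold $D$, so $p_2=1$ by \eqref{ch2}. Lemma \ref{g} gives $m\equiv3\pmod4$, and $n=2m+2$ is divisible by $8$. This is (c).
\end{proof}

\begin{proof}[Proof of Theorem \ref{range}]
A positive defect is even by Theorem \ref{ein}, so Theorem \ref{main} applies. If $N\le2n-4$, then $\delta\ge5$ and only (a) is possible. None of (a), (b), (c) has $n\equiv4\pmod8$.
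\end{proof}

\begin{example}
The join of two copies of $S_{10}$ in $\PP^{31}$ is self-dual of dimension $21$, so it has defect $9$. Its section by seven general hyperplanes has $n=14$, $N=2n-4$ and defect $2$, and it is singular only in codimension $11$. So Theorem \ref{range} fails for varieties that are merely smooth in codimension $10$.
\end{example}

Two questions are left open. We do not know whether case (c) occurs for $n>8$. The arguments also do not cover $\deff(X)=1$, which is the reason for the parity assumption in Theorem \ref{range}. For $k=1$ the identity \eqref{id} yields one relation instead of two, and more Fano manifolds can occur as $\bar D$.

\end{document}
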